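\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\Lat}{\mathcal{L}}
\newcommand{\Int}{\mathbf{Z}}
\newcommand{\nint}{\mathbf{N}}
\newcommand{\Real}{\mathbf{R}}
\newcommand{\Ord}{\mathcal{O}}
\newcommand{\conv}{\mathrm{conv}}
\newcommand{\size}{\mathrm{size}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\eps}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title{The Shadows of the Fibers of a Lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We count the vertices of a fiber of a lattice which become optimal as the
cost vector ranges over a $d$-dimensional space. For a fixed number of
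variables and a lattice of bit size $\varphi$ there are at most
$\varphi^{d-1}$ of them, up to a power of $\log\varphi$, whatever the
dimension of the fiber. We show that the exponent $d-1$ is optimal and that
the power of $\log\varphi$ must grow with the number of variables, and we
give applications to diameters and to convex integer maximization.
\end{abstract}

\maketitle

\section{Introduction}

The aim of this paper is to determine how many optimal solutions an integer
program with a fixed number of variables can have when its cost vector
depends on parameters. We show that, apart from logarithmic factors, the
order of growth is governed by the number of parameters alone, and that
logarithmic factors really occur.

\begin{definition}
Let $\Lat\subseteq\Int^n$ be a lattice of dimension $m\geq 1$, with a basis
given by the columns of $B\in\Int^{n\times m}$. Let $\Delta$ be the largest
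absolute value of an $m\times m$ minor of $B$, which does not depend on the
basis. The {\em bit size} of $\Lat$ is $\varphi:=2+\log\Delta$, where all
logarithms are to base two. The {\em fiber} of $u\in\nint^n$ is
$P_u:=\conv\{v\in\nint^n: u-v\in\Lat\}$. A {\em $d$-shadow} of $P_u$ is its
image under a linear map $\Real^n\to\Real^d$.
\end{definition}

The map $x\mapsto u-Bx$ identifies the integer hull of
$Q_u:=\{x\in\Real^m:Bx\leq u\}$ with $P_u$, so every integer hull with a
vertex is affinely isomorphic to a fiber. Ho\c{s}ten and Maclagan \cite{HM}
encoded the vertices of all fibers of $\Lat$ as the standard monomials of
the {\em vertex ideal} $V_\Lat$. The number of vertices of a single fiber is
well understood. Following work of Shevchenko \cite{Sh} and of Hayes and
Larman \cite{HL}, Cook, Hartmann, Kannan and McDiarmid \cite{CHKM} proved
that it is $O(\varphi^{m-1})$ for fixed $n$, and B\'ar\'any, Howe and
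Lov\'asz \cite{BHL} showed that this order is attained. The survey \cite{Z}
describes further lower bounds, and the form of the upper bound which is
independent of $u$.

One motivation for studying shadows comes from parametric integer
programming. The vertices of a $2$-shadow record the successive optimal
solutions as a cost vector $\omega+t\omega'$ moves along a line. The vertices
of a $d$-shadow are the candidates for the maximum of a convex function of
$d$ linear forms, and they include the extreme efficient outcomes of a
program with $d$ objectives. Even for $d=2$ their number can be exponential
when $n$ grows \cite{Car,OR}. For fixed $n$ one can bound it by the number of
all vertices of the fiber, as in \cite[\S 2.1]{HKLW}. This gives
$O(\varphi^{m-1})$ for every $d$, and we know of no earlier bound which is
better for small $d$.

A second motivation comes from the Gr\"obner fan of the lattice ideal
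$I_\Lat$, which describes the variation of cost vectors for all fibers at
once \cite{ST}. A monomial initial ideal of $I_\Lat$ has one standard
monomial in each fiber. The intersection of all of them is $V_\Lat$
\cite[Theorem 2.3]{HM}, which can have about $\varphi^{m-1}$. It is natural to
ask what happens between these extremes, when we intersect the initial ideals
met by a $d$-dimensional space of weight vectors. Counting these ideals does
not answer the question, since a line can meet exponentially many of them
(Example \ref{manycones}).

In Section 2 we attach to an optimal vertex and a rational subspace a
polytope, called a cap, which locates the vertex inside the corresponding
slice of $Q_u$. Slicing a lattice-free body along its short lattice vectors
is the idea behind Lenstra's algorithm \cite{Len}, and Kannan \cite{Kan}
followed such slicings as the right-hand side varies. We follow them as the
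cost vector varies, keeping track only of orders of magnitude.

In Section 3 we use caps to prove our upper bound (Theorem \ref{upper} and
Corollary \ref{shadow}). For fixed $n$, every $d$-shadow of every fiber has
$$O\bigl(\varphi^{d-1}(\log\varphi)^{2^m}\bigr)$$
vertices. The same bound holds for cost vectors which depend polynomially on
$d-1$ parameters. In particular, the number of breakpoints of a one-parameter
integer program is almost linear in $\varphi$ in every fixed dimension. We
deduce that the graph of a fiber has almost linear diameter, and that
maximizing a convex function of a fixed number of linear forms over a bounded
fiber is fixed-parameter tractable in $n$.

The bound of \cite{CHKM} has no factor $\log\varphi$, so one might expect that
this factor can be removed. In Section 4 we show that it cannot
(Theorem \ref{lower}). For all $d\geq2$ and $k\geq1$ there are fibers in
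$O(dk^2)$ variables which have a $d$-shadow with
$$\Omega\bigl(\varphi^{d-1}(\log\varphi)^{k(d-1)}\bigr)$$
vertices. Thus the number of breakpoints can be superlinear in fixed
dimension, and no single power of $\log\varphi$ is enough for all dimensions.
We do not determine how fast the best power grows with $n$.

\section{Boxes and Caps}

This section prepares the geometric tools for the upper bound. Here and in
Section 3 we assume $d\geq2$, and constants implied by the $O$-notation depend
only on $n$, $d$, and the degree of the family of cost vectors.

A subspace $U\subseteq\Real^m$ is {\em rational} if it is spanned by integer
vectors. It carries the lattice $U\cap\Int^m$, and a quotient of two rational
subspaces carries the image lattice. We write $\pi_U$ for the projection
$\Real^m\to\Real^m/U$.

\begin{definition}
Let $U$ be one of these spaces, with lattice $\Lambda$. For $s\geq1$, an
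{\em $s$-box} is a set
$$\Bigl\{x_0+\sum_i\xi_ie_i\;:\;|\xi_i|\leq2^s\Bigr\},$$
where $x_0\in U$ and the $e_i$ form a basis of $\Lambda$. The {\em covering
radius} $\mu(C)$ of a convex body $C\subset U$ is the least $\mu$ with
$\mu C+\Lambda=U$, and it is zero if $U=0$. A convex body $D=-D$ defines a norm
$|\cdot|_D$. We let $\size(D)$ be the least $s\geq0$ such that
$|z|_D\geq2^{-s}$ for all nonzero $z\in\Lambda$.
\end{definition}

An $s$-box has $2^{O(s)}$ lattice points. If a convex body $C$ lies in an
$s$-box, then $\size(C-C)\leq s+1$. Part (b) of the next lemma is in the
spirit of the decomposition of Frank and Tardos \cite{FT}.

\begin{lemma}\label{boxes}
Let $s\geq1$.
\begin{enumerate}
\item[(a)] A symmetric convex body of size at most $s$ lies in an $O(s)$-box.
\item[(b)] Let $f$ be an affine function and $E$ an $s$-box. The numbers
$\log|f(z)|$, where $z$ is a lattice point of $E$ with $f(z)\neq0$, are covered
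by $m+1$ intervals of length $O(s)$.
\item[(c)] Let $U'\subseteq U$ be rational subspaces, and let
$p:\Real^m\to\Real^m$ be an affine map which is constant on the cosets of $U$
and satisfies $p(x)\in x+U$. Let $X\subset\Int^m$. If $\pi_U(X)$ lies in an
$s$-box, and $\{\pi_{U'}(x-p(x)):x\in X\}$ lies in an $s$-box of $U/U'$, then
$\pi_{U'}(X)$ lies in an $O(s)$-box.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) By John's theorem we may assume, at the cost of a constant factor, that
the body $D$ is an ellipsoid. A reduced basis $(e_i)$ has bounded orthogonality
defect \cite{LLL}, so Cramer's rule gives
$|\xi_i|\,|e_i|_D=O(|\sum_j\xi_je_j|_D)$. Since $|e_i|_D\geq2^{-s}$, the points
of $D$ have coordinates $O(2^s)$.

(b) Suppose that $Y\subseteq Z$ are sets of lattice points of $E$ with the same
affine hull. By Cramer's rule, each point of $Z$ is an affine combination of
at most $m+1$ points of $Y$ with coefficients $2^{O(s)}$. Hence
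$\max_Z|f|\leq2^{cs}\max_Y|f|$ for a constant $c$. Let $Z_0$ consist of all
lattice points of $E$, and put
$$Z_{i+1}=\{z\in Z_i:|f(z)|<2^{-cs}\textstyle\max_{Z_i}|f|\}.$$
The dimension of the affine hull drops at each step, so the sequence reaches
the empty set within $m+1$ steps. The nonzero values of $|f|$ on
$Z_i\setminus Z_{i+1}$ differ by a factor of at most $2^{cs}$.

(c) Choose lattice coordinates $(z,y)$ on $\Real^m/U'$ in which $U/U'$ is given
by $z=0$ and the two boxes are cubes. In these coordinates $p$ sends $(z,y)$ to
$(z,Nz+y_0)$ for a real matrix $N$. On $X$ the entries of $z$ and of $y-Nz$ vary
by at most $2^{s+1}$. Round the entries of $N$ to get an integer matrix $N'$.
The entries of $y-N'z$ then vary by $O(2^s)$, and
$(z,y)\mapsto(z,y-N'z)$ is a unimodular change of coordinates.
\end{proof}

\begin{lemma}\label{dense}
Let $C$ be a convex body in a rational subspace $U$, and let $D=C-C$.
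\begin{enumerate}
\item[(a)] We have $\mu(C)\leq(m+1)\mu(D)$.
\item[(b)] Let $U'\subset U$ be a rational subspace, let $g$ be a nonzero
lattice vector of $U/U'$ with $|g|_{\pi_{U'}D}\leq\alpha\leq1$, and let
$U''\subseteq U$ be the preimage of $\Real g$. Then
$$\mu(D\cap U'')\leq\mu(D\cap U')+\alpha,\qquad
\size(\pi_{U''}D)=O\bigl(1+\size(\pi_{U'}D)\bigr),$$
where the covering radii are taken in $U''$ and $U'$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) If we translate the centroid of $C$ to the origin, then $-C\subseteq mC$ by
the Minkowski--Radon inequality. Hence $D\subseteq(m+1)C$.

(b) Lift $g$ to a vector $g_0$ with $|g_0|_D\leq\alpha$. Modulo the lattice,
every point of $U''$ has the form $\xi g_0+x$ with $|\xi|\leq1/2$ and $x\in U'$.
Reducing $x$ modulo the lattice of $U'$ gives the first claim. Next, every
lattice point of $\pi_{U''}D$ lifts to a lattice point of $2\pi_{U'}D$, because
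we can adjust any lift by a multiple of $g$. By Lemma \ref{boxes}(a) there are
$2^{O(1+\size(\pi_{U'}D))}$ such points. A body of size $s$ contains at least
$2^s$ lattice points, namely multiples of a shortest vector. This gives the
second claim.
\end{proof}

We now fix a polytope $K\subset\Real^m$, defined by $n$ inequalities with real
coefficients, and a set $S$ of lattice points in its interior. We assume that
each $v\in S$ maximizes a linear form $w_v$ on $K\cap\Int^m$, and that $w_v$
vanishes on no nonzero integer vector.

\begin{definition}\label{frame}
Let $U\neq0$ be a rational subspace, let $E\subset\Real^m$ be an $s$-box, and let
$a_j\cdot x\leq b_j$ be the $n+2m$ inequalities defining $K\cap E$. A {\em frame}
is a triple $(U,E,\beta)$, where $\beta$ is a set of indices such that the
$a_j$, $j\in\beta$, restrict to a basis of $U^*$. We scale these inequalities so
that
$$\max\{|a_j\cdot x|:x\in(E-E)\cap U\}=1\qquad(j\in\beta).$$
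Let $p(x)$ be the point of $x+U$ at which the inequalities in $\beta$ are tight,
and put $\sigma_j(x)=b_j-a_j\cdot p(x)$ for all $j$. For a linear form $w$, define
$y_j(w)$ by $w|_U=\sum_{j\in\beta}y_j(w)\,a_j|_U$. The frame {\em fits} $v\in S$
if $v$ is in the interior of $E$, and all $\sigma_j(v)$ and $y_j(w_v)$ are
nonnegative.
\end{definition}

The functions $p$ and $\sigma_j$ are affine and are constant on the cosets of
$U$, and the $y_j$ are linear. A frame fits $v$ when $\beta$ is an optimal basis
for maximizing $w_v$ over the slice $K\cap E\cap(v+U)$. So for given $U$ and
$E$, every $v\in S$ in the interior of $E$ is fitted by one of $O(1)$ frames.

Suppose that the frame fits $v$. Since $w_v|_U\neq0$, we can define
$$\eta_j(v)=\max\Bigl(\gamma,\ \frac{y_j(w_v)}{\max_l y_l(w_v)}\Bigr)
\quad(j\in\beta),\qquad\text{where }\gamma=\frac{2^{-m(s+2)}}{m}.$$
For $0<\eps\leq1$ let
$$C(v,\eps)=\{x\in U: a_j\cdot x\leq\sigma_j(v)\text{ for all }j,\ \
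a_j\cdot x\geq-\eps/\eta_j(v)\text{ for }j\in\beta\}.$$
By our scaling, $p(v)+C(v,1)$ is the whole slice, which is full-dimensional in
$v+U$. For $\eps\leq\eps'$ we have
$C(v,\eps)\subseteq C(v,\eps')\subseteq(\eps'/\eps)\,C(v,\eps)$. Hence
$\mu(C(v,\eps))$ is a continuous nonincreasing function of $\eps$, and it tends
to infinity as $\eps\to0$.

\begin{definition}
Let $\eps(v)$ be the least $\eps\in(0,1]$ with $\mu(C(v,\eps))\leq1$, and let
$\eps(v)=1$ if there is none. The {\em cap} of $v$ in the given frame is
$C(v):=C(v,\eps(v))$. We put $D(v):=C(v)-C(v)$.
\end{definition}

\begin{lemma}\label{cap}
Suppose that a frame fits $v$ and $v'$, and let $\lambda\geq1$.
\begin{enumerate}
\item[(a)] We have $\mu(C(v))\geq1$ and $v-p(v)\in mC(v)\subseteq mD(v)$.
\item[(b)] If $\eps(v)\leq\eps(v')$, and if $\sigma_j(v)\leq\lambda\sigma_j(v')$
and $\eta_j(v')\leq\lambda\eta_j(v)$ for all $j$, then
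$D(v)\subseteq\lambda D(v')$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (b) follows by comparing the inequalities defining $C(v)$ and $C(v')$. In
(a), the bound on $\mu$ follows from continuity, and $C(v)\subseteq D(v)$ because
$0\in C(v)$. Write $C$, $\eps$, $p$, $\eta_j$ for the data of $v$. It remains to
show that $v-p\in mC$. This is clear if $\eps=1$, so assume $\mu(C)=1$. Scale
$w_v$ so that the largest of the numbers $y_j=y_j(w_v)$ is $y_l=1$.

We first check that $\eps\geq\gamma$. Let $r=\dim U$ and $G=(E-E)\cap U$, and
normalize volume in $U$ so that the lattice has determinant one. Then
$\vol(C)\geq1$, while $\vol(G)\leq2^{r(s+2)}$ by Minkowski's convex body theorem.
The cap lies in $\{x\in G:|a_l\cdot x|\leq\eps\}$. This slab has volume at most
$r\eps\,\vol(G)$, since the central section of $G$ is the largest of the parallel
sections and $G$ contains a double cone over it. Hence $\eps\geq\gamma$.

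Since $\mu(C)=1$, there is a lattice point $z$ in $p+C$. It lies in $K$, so
$$\sum_{j\in\beta}y_j\,a_j\cdot(p-v)=w_v(p-v)\leq w_v(p-z)
\leq\sum_{j\in\beta}\frac{y_j\eps}{\eta_j}\leq m\eps .$$
All terms on the left are nonnegative. Thus $a_j\cdot(p-v)\leq m\eps/\eta_j$
whenever $\eta_j=y_j$. For the other $j\in\beta$ we have $\eta_j=\gamma$, and then
$a_j\cdot(p-v)\leq1\leq\eps/\eta_j$. Finally,
$a_j\cdot(v-p)\leq\sigma_j(v)\leq m\sigma_j(v)$ for all $j$, because
$v\in K\cap E$.
\end{proof}

\section{The Optimal Vertices of a Family of Cost Vectors}

In this section we prove the upper bound, first for polytopes in a box and
then for fibers. We keep $K$ and $S$ as above, and assume in addition that
$w_v=w(t_v)$, where $t_v\in\Real^{d-1}$ and $w$ is a polynomial map of bounded
degree from $\Real^{d-1}$ to the linear forms on $\Real^m$. The number of
parameters enters through one fact only: $H\geq1$ real polynomials of bounded
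degree in $d-1$ variables take $O(H^{d-1})$ sign vectors in $\{-,0,+\}^H$
\cite{War,PR}. When $w$ is affine this is the usual bound on the number of
faces of a hyperplane arrangement.

The plan is to partition $S$ into sets which lie in smaller and smaller boxes.
Passing from $s$-boxes to $s'$-boxes will multiply the number of sets by
$O((s/s')^{d-1})$. The point is to do this in a bounded number of rounds, and
the following definition provides the measure of progress. Put
$\alpha_0=(m+1)^{-2}$, and fix a constant $s_*\geq2$ with
$2^{-s_*/4}\leq\alpha_0$.

\begin{definition}
A {\em $c$-state of scale $s\geq s_*$} consists of a set $X\subseteq S$, a chain
of rational subspaces
$$\Real^m=U_0\supsetneq U_1\supsetneq\cdots\supsetneq U_q=0,$$
and frames $(U_i,E_i,\beta_i)$, $0\leq i<q$, which fit every $v\in X$. We mark
the data of the $i$-th frame with a subscript $i$, and require the following
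for all $i<q$.
\begin{enumerate}
\item[(i)] For each $j\in\beta_i$, the numbers $\log\eta_{ij}(v)$, $v\in X$, lie
in an interval of length $cs$.
\item[(ii)] $\size(\pi_{U_{i+1}}D_i(v))\leq cs$ for all $v\in X$.
\item[(iii)] $\mu(D_i(v)\cap U_{i+1})\leq\alpha_0\dim U_{i+1}$ for all $v\in X$.
\end{enumerate}
The {\em type} of the state is the sequence $(\dim U_1,\ldots,\dim U_q)$.
\end{definition}

\begin{lemma}\label{split}
The set $X$ of a $c$-state of scale $s$ can be partitioned into parts, each
labeled by a number $s'=O(s)$ in $\{s_*,2s_*,4s_*,\ldots\}$, as follows. There
are $O((s/s')^{d-1})$ parts with label $s'$. A part with label $s_*$ has $O(1)$
elements. A part with label $s'>s_*$ is the set of an $O(1)$-state of scale $s'$
whose type is lexicographically larger than the given one. The implied
constants may depend on $c$.
\end{lemma}

\begin{proof}
Label $v\in X$ by the least $s'\in\{s_*,2s_*,4s_*,\ldots\}$ such that
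\begin{equation}\label{label}
\size(\pi_{U_{i+1}}D_i(v))\leq s'\qquad\text{for all }i<q.
\end{equation}
By (ii) we have $s'=O(s)$. We fix $s'$, consider only the points with this
label, and put $\lambda=2^{s'/4}$.

We first sort the points by their cost vectors. Using $O(s/s')$ thresholds in
all, cut the intervals in (i) into pieces of length at most $s'/4$. For a
threshold $\tau$, the inequality $\eta_{ij}(v)\geq\tau$ holds always if
$\tau\leq\gamma_i$. Otherwise it holds exactly when
$$y_{ij}(w(t_v))-\tau\,y_{il}(w(t_v))\geq0\qquad\text{for all }l\in\beta_i.$$
So the pieces containing the numbers $\log\eta_{ij}(v)$ are determined by the
signs of $O(s/s')$ polynomials at $t_v$. This gives $O((s/s')^{d-1})$ parts, on
each of which every $\eta_{ij}$ varies by a factor of at most $\lambda$. From now
on each part is only split into $O(1)$ further parts.

Next we locate the points, working down the chain. Suppose that $Y$ is a part
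for which $\pi_{U_i}(Y)$ lies in an $O(s')$-box; this is trivially true for
$i=0$. The $\sigma_{ij}$ are affine functions on $\Real^m/U_i$, and they are
nonnegative on $Y$. By Lemma \ref{boxes}(b) we can split $Y$ into $O(1)$ parts on
which each $\sigma_{ij}$ either vanishes or is positive and varies by a factor of
at most $\lambda$. On such a part, which we again call $Y$, Lemma \ref{cap}(b)
gives
\begin{equation}\label{compare}
D_i(v)\subseteq\lambda D_i(v')\qquad\text{whenever }\eps_i(v)\leq\eps_i(v').
\end{equation}
Choose $v^+\in Y$ with $\eps_i(v^+)$ largest. By Lemma \ref{cap}(a), all the
vectors $v-p_i(v)$, $v\in Y$, lie in $m\lambda D_i(v^+)$. The image of this body in
$U_i/U_{i+1}$ has size $O(s')$ by (\ref{label}). Parts (a) and (c) of Lemma
\ref{boxes} now show that $\pi_{U_{i+1}}(Y)$ lies in an $O(s')$-box. We do this
for $i=0,\ldots,q-1$. At the end, each part $Y$ lies in the interior of an
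$O(s')$-box $E$ and satisfies (\ref{compare}) for all $i$. If $s'=s_*$, then $Y$
has $O(1)$ elements and we are done.

Suppose that $s'>s_*$. For each $v\in Y$ there is then an $i$ with
$\size(\pi_{U_{i+1}}D_i(v))>s'/2$, and after another splitting we may assume that
the same $i$ works for all $v\in Y$. Choose $v^-\in Y$ with $\eps_i(v^-)$
smallest. There is a nonzero lattice vector $g\in U_i/U_{i+1}$ of norm at most
$2^{-s'/2}$ with respect to $\pi_{U_{i+1}}D_i(v^-)$. By (\ref{compare}), its norm
with respect to $\pi_{U_{i+1}}D_i(v)$ is at most $2^{-s'/4}\leq\alpha_0$ for
{\em every} $v\in Y$. Let $U'\subseteq U_i$ be the preimage of $\Real g$. Lemma
\ref{dense}(b), together with (iii) and (\ref{label}), shows that for all
$v\in Y$
\begin{equation}\label{newspace}
\mu(D_i(v)\cap U')\leq\alpha_0\dim U',\qquad \size(\pi_{U'}D_i(v))=O(s').
\end{equation}
We have $U'\neq U_i$, since otherwise Lemma \ref{dense}(a) would give
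$\mu(C_i(v))\leq(m+1)m\alpha_0<1$, contradicting Lemma \ref{cap}(a).

We now replace the chain by
$$U_0\supsetneq\cdots\supsetneq U_i\supsetneq U'\supsetneq0.$$
We keep the frames with indices $0,\ldots,i$, discard the later ones, and split
$Y$ into $O(1)$ parts, each fitted by a frame $(U',E,\beta)$. This produces
$O(1)$-states of scale $s'$. Indeed, for the retained frames, (i) holds by the
sorting of cost vectors, while (ii) and (iii) follow from (\ref{label}),
(\ref{newspace}) and the old condition (iii). For the new frame, (i) holds
because $\log(1/\gamma)=O(s')$, (ii) holds because its caps lie in translates of
$E$, and (iii) is trivial. The first $i$ entries of the type are unchanged and
the next has increased by one.
\end{proof}

\begin{proposition}\label{inbox}
Let $K\subset\Real^m$ be a polytope defined by $n$ inequalities and contained in
a $T$-box, where $T\geq2$. Let $w(t)$, $t\in\Real^{d-1}$, be a polynomial family
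of linear forms of bounded degree. Then the number of points which are the
unique maximizer of some $w(t)$ on $K\cap\Int^m$ is
$O(T^{d-1}(\log T)^{2^m})$.
\end{proposition}

\begin{proof}
Let $S$ be the set of these points, and choose a parameter $t_v$ for each
$v\in S$. Adding a small generic constant form to $w$ keeps each $v$ optimal, and
ensures that no $w(t_v)$ vanishes on a nonzero integer vector. Relaxing the
inequalities slightly puts $S$ in the interior of $K$ without adding lattice
points. After increasing $T$ by a constant we may assume that $T\geq s_*$ and
that $K$ lies in the interior of a $T$-box $E$. Sorting $S$ by the frames
$(\Real^m,E,\beta)$ divides it into $O(1)$ sets, each of which is an $O(1)$-state
of scale $T$ with chain $\Real^m\supsetneq0$.

Apply Lemma \ref{split} repeatedly. A type is a strictly decreasing sequence of
integers less than $m$ which ends in zero, so there are $2^{m-1}$ types. Hence the
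process stops after at most $2^{m-1}$ rounds, and all constants remain bounded.
Each final part has $O(1)$ elements, and it arises from a sequence of scales
$T=s_0,s_1,\ldots,s_h=s_*$ with $h\leq2^{m-1}$. The number of final parts with a
given sequence is
$$O\Bigl(\prod_{i=1}^h(s_{i-1}/s_i)^{d-1}\Bigr)=O(T^{d-1}).$$
Since each $s_i$ takes $O(\log T)$ values, the result follows.
\end{proof}

We can now prove the main result of this section.

\begin{theorem}\label{upper}
Let $\Lat\subseteq\Int^n$ be a lattice of dimension $m$ and bit size $\varphi$, and
let $\omega:\Real^{d-1}\to\Real^n$ be a polynomial map. For every $u\in\nint^n$, the
number of vertices of $P_u$ which are the unique minimizer of some cost vector
$\omega(t)$ is
$$O\bigl(\varphi^{d-1}(\log\varphi)^{2^m}\bigr).$$
The implied constant depends only on $n$, $d$ and the degree of $\omega$.
\end{theorem}

\begin{proof}
Such a vertex is $u-Bz$, where $z$ is the unique maximizer of $w=\omega(t)B$ on
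$Q_u\cap\Int^m$. The polyhedron $Q_u$ is pointed and has the same recession cone
as its integer hull, so $w$ attains its maximum on $Q_u$ at a vertex $p$. We
recall the proximity argument of \cite{CGST}. Consider the pointed cone of all $g$
such that every entry of $Bg$ is zero or has the sign of the same entry of
$B(z-p)$. By Cramer's rule its extreme rays are spanned by integer vectors $g$
with $\|Bg\|_\infty\leq\Delta$. Write $z-p=\sum\lambda_ig_i$ with at most $m$ such
vectors and $\lambda_i\geq0$. If $\lambda_i\geq1$, then both $p+g_i$ and $z-g_i$ lie
in $Q_u$. The first gives $w\cdot g_i\leq0$, and then the second contradicts the
uniqueness of $z$.

Hence $z\in p+G$, where $G=\{x:\|Bx\|_\infty\leq m\Delta\}$. Since
$\size(G)\leq\log(m\Delta)$, the polytope $Q_u\cap(p+G)$ lies in an
$O(\varphi)$-box. It is defined by $3n$ inequalities. We apply Proposition
\ref{inbox} to it for each of the at most $\binom{n}{m}$ vertices $p$ of $Q_u$.
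\end{proof}

\begin{cor}\label{shadow}
Every $d$-shadow of a fiber has $O(\varphi^{d-1}(\log\varphi)^{2^m})$ vertices. The
same bound holds for the number of standard monomials, in any one fiber, of the
ideal $\bigcap_\omega in_\omega(I_\Lat)$, where $\omega$ runs over the generic weight
vectors in a $d$-dimensional subspace of $\Real^n$.
\end{cor}

\begin{proof}
Up to positive scaling, the nonzero vectors of a $d$-dimensional space are covered
by $2d$ affine subspaces of dimension $d-1$. The standard monomial of
$in_\omega(I_\Lat)$ in a fiber is the unique minimizer of $\omega$, so the second
statement follows from Theorem \ref{upper}.

For the first, let $\psi$ be the projection. For each vertex of $\psi(P_u)$ choose
a form $c$ in one of the $2d$ affine subspaces which is minimized only at that
vertex. Let $\omega_0$ be a positive vector which takes distinct values on the
vertices of $P_u$. For small $\kappa>0$, each of the finitely many cost vectors
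$c\circ\psi+\kappa\omega_0$ has a unique minimizer on $P_u$, and this maps to the
corresponding vertex of the shadow. These cost vectors again lie in $2d$ affine
families.
\end{proof}

\begin{example}\label{manycones}
Let $\Lat=\{(a,b)\in\Int^2:a\equiv b\bmod N\}$, so that $\Delta=N$. For $0<i<N$ the
fiber of $(i,0)$ has the two vertices $(i,0)$ and $(0,N-i)$. The minimizer of
$\omega=(1,t)$ changes from one to the other at $t=i/(N-i)$. This line therefore
meets at least $N$ Gr\"obner cones, although each fiber contributes at most one
breakpoint. So the analogue of Theorem \ref{upper} for the Gr\"obner fan is false.
\end{example}

The case $d=2$ of the theorem produces short paths. Rubin's integer hulls in the
plane \cite{Rub} have $\Omega(\varphi)$ vertices, so the next bound is optimal up to
the logarithmic factor.

\begin{cor}
For fixed $n$, any two vertices of a fiber are joined by a path of
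$O(\varphi(\log\varphi)^{2^m})$ edges.
\end{cor}

\begin{proof}
Choose cost vectors in the interiors of the two normal cones, generic enough that
the segment between them meets no cone of codimension two or more in the normal
fan. The successive optimal vertices along the segment are then adjacent, and
Theorem \ref{upper} bounds their number.
\end{proof}

Enumerating all vertices of a fiber, as in \cite[\S2.1]{HKLW}, takes a time which
is polynomial for fixed $n$, but of a degree that grows with $n$. For shadows the
degree can be made independent of $n$.

\begin{cor}
Fix $d$. Let $A$, $b$ and $C$ be integer data of total binary length $N$, where $C$
is a $d\times n$ matrix and $F=\{v\in\nint^n:Av=b\}$ is finite and nonempty. The
vertices of $\conv(CF)$ can be listed in time $f(n)N^{O(1)}$, where the exponent
depends only on $d$. Hence any convex function of $Cv$, given by a comparison
oracle, can be maximized over $F$ in this time.
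\end{cor}

\begin{proof}
Let $f$ denote various functions of $n$. We may assume that $\ker(A)\neq0$. The
lattice $\ker(A)\cap\Int^n$ has bit size $O(N)$, so by Corollary \ref{shadow} there
are at most $f(n)N^d$ vertices. Lenstra's algorithm \cite{Len} optimizes a linear
form over $CF$ in time $f(n)N^{O(1)}$, and with lexicographic tie-breaking it
returns a vertex. Given a nonempty list of vertices, we compute inequalities for
its convex hull, which takes polynomial time because $d$ is fixed. We then test
each inequality by optimizing its left-hand side. Either all of them are valid and
the list is complete, or we find a new vertex.
\end{proof}

\section{Fibers with Large Shadows}

In this section we show that the logarithmic factors in Theorem \ref{upper} are
necessary. As in \cite{Rub} and \cite{BHL}, we start from the convex chain formed
by the powers $g^x$ of a unit in a real number field. We then replace the $x$-th
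vertex by a small copy of another chain, whose bit size is proportional to the
largest power of three dividing $x$. These powers add up to about $T\log T$ over
$x\leq T$, and the construction can be iterated. The difficulty is that placing the
copies requires multiplying by the variable $g^x$, using a bounded number of linear
inequalities. For a different use of Diophantine approximation to store data in a
bounded number of inequalities, see \cite{NP}.

Let $\theta=(3+\sqrt5)/2$. We regard $\Real^2$ as a ring under coordinatewise
multiplication and identify an integer $R$ with $(R,R)$. Put
$g=(\theta,\theta^{-1})$ and $\Ord=\Int+\Int g$. This lattice is the ring of integers
of $\mathbf{Q}(\sqrt5)$ in its two real embeddings, and $g$ is a unit. The lattice
is closed under swapping the coordinates, and for $y=(y_1,y_2)\in\Ord$ the numbers
$y_1+y_2$ and $y_1y_2$ are integers, the latter nonzero if $y\neq0$.

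We write $|\xi|$ for the maximum norm on $\Real^2$, and $\|\xi\|$ for the distance from
$\xi$ to $\Ord$ in this norm. A nonzero $y\in\Ord$ has $|y|\geq1$, so $\|\xi\|=|\xi|$
when $|\xi|<1/2$. Also $\|y\xi\|\leq|y|\,\|\xi\|$ for $y\in\Ord$. The notation
$a\asymp b$ means that $a/b$ lies between two positive constants.

We need a point of the torus $\Real^2/\Ord$ which returns close to itself very often
under multiplication by $g$, but which is not too close to any torsion point. We
obtain it by feeding a Toeplitz sequence \cite{JK} into the standard coding of a
hyperbolic toral automorphism by two-sided digit expansions \cite{Schm}.

\begin{lemma}\label{delta}
There is a point $\delta\in\Real^2$ such that
\begin{enumerate}
\item[(a)] $\|(g^x-1)\delta\|=O(\theta^{-3^j/2})$ whenever $3^j$ divides $x$, and
\item[(b)] $\|y\delta\|=\Omega(|y|^{-15})$ for all nonzero $y\in\Ord$.
\end{enumerate}
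\end{lemma}

\begin{proof}
For a bounded sequence of integers $a=(a_p)_{p\in\Int}$ put
$$[a]=\Bigl(\sum_{p>0}a_p\theta^{-p},\ -\sum_{p\leq0}a_p\theta^{p}\Bigr).$$
If $a'_p=a_{p+1}$, then $g[a]-[a']=(a_1,a_1)\in\Ord$. So modulo $\Ord$, multiplication
by $g$ shifts the sequence. Let $\nu_p$ be the exponent of $3$ in $2p+1$, let
$a_p\in\{0,1\}$ be the parity of $\nu_p$, and set $\delta=[a]$. If $3^j$ divides $x$,
then $a_{p+x}=a_p$ whenever $|2p+1|<3^j$. This proves (a).

For (b), let $a^{(l)}_p\in\{0,1\}$ be the parity of $\min(\nu_p,l)$. This sequence has
period $3^l$. So if $h=g^{3^l}-1$ and $e=[a-a^{(l)}]$, then $h\delta\equiv he$ modulo
$\Ord$. The entries of $a-a^{(l)}$ have absolute value at most one. They vanish for
$|2p+1|<3^{l+1}$, and are nonzero for $2p+1=\pm3^{l+1}$. Since
$\sum_{i\geq1}\theta^{-i}<1$, both coordinates of $e$ have absolute value
$\asymp\theta^{-3^{l+1}/2}$. As $|h|\leq\theta^{3^l}$, we get
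$|yhe|\leq c\,|y|\,\theta^{-3^l/2}$ for a constant $c$. Take the least $l\geq0$ for which
this bound is less than $1/2$. Then $\theta^{3^l}=O(|y|^6)$. Since $yh$ is a nonzero
element of $\Ord$,
$$\theta^{3^l}\|y\delta\|\geq\|yh\delta\|=|yhe|=\Omega(\theta^{-3^{l+1}/2}).$$
Hence $\|y\delta\|=\Omega(\theta^{-5\cdot3^l/2})=\Omega(|y|^{-15})$.
\end{proof}

The next lemma is classical. It allows an integer program to compute powers and
roots up to constant factors.

\begin{lemma}\label{power}
Fix $r\geq1$, and let $f_r(a)=\sum_{i=0}^ra_i2^{i/(r+1)}$ for $a\in\Int^{r+1}$. For an
integer $R\geq1$, let $\tau_r(R)$ be the least positive value of $f_r(a)$ with all
$|a_i|\leq R$. Then $\tau_r(R)\asymp R^{-r}$.
\end{lemma}

\begin{proof}
For $a\neq0$ the number $f_r(a)$ is a nonzero algebraic integer. Its norm has absolute
value at least one, and its images under the other $r$ embeddings of
$\mathbf{Q}(2^{1/(r+1)})$ are $O(R)$. This gives the lower bound. The $(R+1)^{r+1}$
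values with $0\leq a_i\leq R$ are distinct and lie in an interval of length $O(R)$, so
two of them differ by $O(R^{-r})$.
\end{proof}

It is convenient to optimize lexicographically, and to pass to a shadow at the end.

\begin{definition}
A {\em program} consists of a finite set $X$, given as the set of integer solutions of
finitely many strict or weak linear inequalities with real coefficients, and an ordered
list of {\em stages}. A {\em fixed} stage is a real linear function $f$ of the variables,
and its cost is $f$. A {\em varying} stage is a $\Int$-linear function $y$ of the variables
with values in $\Ord$, and its cost in the direction $\omega\in\Real^2_{>0}$ is
$\omega\cdot y$. A {\em solution} for $\omega$ is a point of $X$ which minimizes the list of
costs lexicographically. If all solutions for $\omega$ give the same list of values to the
varying stages, this list is called the {\em outcome} of $\omega$. Its {\em height} is the
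largest $|y|$ among its entries.
\end{definition}

A variable in $\Ord$ stands for two integer variables. A condition $\|\xi\|\leq\rho$, with
$\xi$ and $\rho$ affine in the variables, is expressed by one new variable in $\Ord$ and
four inequalities.

\begin{proposition}\label{program}
For each $k\geq0$ there are $c_k,h_k>0$ with the following property. For every integer
$T\geq h_k$ there is a program $\Pi_k$ with $O((k+1)^2)$ variables and inequalities, and
with all variables bounded by $2^{40T}$ in absolute value, which has at least
$c_kh(\log h)^k$ outcomes of height at most $2^h$ whenever $h_k\leq h\leq T$.
\end{proposition}

\begin{proof}
We always include the bounds $\pm2^{40T}$ among the inequalities. The program $\Pi_0$ has
one variable $z\in\Ord$, the constraints $z_1,z_2>0$, and the single varying stage $z$.
Consider a direction
\begin{equation}\label{direction}
\omega=(a\theta^{-x},\,b\theta^{x}),\qquad a,b>0,\quad 2/3<a/b<3/2,
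\end{equation}
where $1\leq x\leq T$ is an integer. If $z=g^xy$, then $\omega\cdot z=ay_1+by_2$. The integer
$y_1+y_2$ is at least $2\sqrt{y_1y_2}\geq2$, with equality only for $y=1$. So for $y\neq1$ the
cost is at least $3\min(a,b)>a+b$, and the outcome is $z=g^x$. Since $\theta<4$, taking
$x\leq h/2$ settles the case $k=0$.

For $k\geq1$, define an injective map $M:\Ord\to\Ord$ by
$$My=(3y_1-2y_2,\ 3y_2-2y_1),$$
so that $|My|\leq5|y|$. The program $\Pi_k$ has the following variables, constraints and
stages, in this order.
\begin{enumerate}
\item A variable $z\in\Ord$ with $z_1,z_2>0$. The varying stage is $z$.
\item A positive integer multiple $\rho_0$ of $2^{-30T}$ with $\|(z-1)\delta\|\leq\rho_0$. The
fixed stage is $\rho_0$.
\item An integer $R\geq1$ and a vector $e\in\Int^{19}$ with $|e_i|\leq R$ and
$0<f_{18}(e)\leq\rho_0$. The fixed stage is $R$.
\item A vector $e'\in\Int^{17}$ with $|e'_i|\leq R$ and $\rho:=f_{16}(e')>0$. The fixed stage is
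$\rho$.
\item A variable $\zeta\in\Ord$ with $\zeta_1,\zeta_2>0$ and $\|(\zeta-R)\delta\|\leq\rho$. The
varying stage is $\zeta$.
\item A separate copy of the variables and constraints of $\Pi_{k-1}$, and for each of its
varying stages $y$ a new variable $\hat y\in\Ord$ with
$$|My|\leq R,\qquad|\hat y_1|\leq\zeta_1,\qquad|\hat y_2|\leq\zeta_2,\qquad
\|(\hat y-My)\delta\|\leq\rho.$$
The stages are those of $\Pi_{k-1}$ in their given order, with each varying stage $y$
replaced by $\hat y$.
\end{enumerate}
By induction $\Pi_k$ has $2k+1$ varying stages. So it has $O(k)$ more variables and
inequalities than $\Pi_{k-1}$, and $O((k+1)^2)$ in all.

Let $1\leq x\leq T/4$, and let $\omega$ be as in (\ref{direction}). We optimize the stages in
turn, each time ignoring the constraints of the later items. This is justified provided
that the values we find extend to a feasible point, which we check at the end.

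As for $\Pi_0$, item (1) gives $z=g^x$. Put $\nu=\|(g^x-1)\delta\|$. By Lemma \ref{delta}(b) we
have $\nu=\Omega(\theta^{-15x})$, so $\nu\geq2^{-30T}$ for large $T$, and item (2) gives
$\nu\leq\rho_0\leq2\nu$. Item (3) gives the least $R=R(x)$ with $\tau_{18}(R)\leq\rho_0$, and item
(4) gives $\rho=\tau_{16}(R)$. As $\nu$ is bounded above, Lemma \ref{power} shows that
$$\nu\asymp R^{-18}\qquad\text{and}\qquad\rho\asymp R^{-16}.$$
The two parts of Lemma \ref{delta} now give
\begin{equation}\label{Rbounds}
R(x)=O(\theta^x),\qquad\text{and}\qquad
R(x)=\Omega(\theta^{3^j/36})\ \text{ if }3^j\text{ divides }x.
\end{equation}

Suppose that $R$ exceeds a suitable absolute constant. We claim that for $y,y'\in\Ord$ with
$|y|,|y'|\leq3R$,
\begin{equation}\label{multiply}
\|(g^xy'-y)\delta\|\leq\rho\quad\Longleftrightarrow\quad y'=y.
\end{equation}
Indeed, $(g^xy'-y)\delta=y'(g^x-1)\delta+(y'-y)\delta$. The first summand is within
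$3R\nu=O(R^{-17})$ of $\Ord$. The second is zero if $y'=y$, and otherwise it is at distance
$\Omega(R^{-15})$ from $\Ord$ by Lemma \ref{delta}(b). Since $\rho\asymp R^{-16}$, the claim
follows.

In item (5) write $\zeta=g^xy'$. The choice $y'=R$ is feasible by (\ref{multiply}). Any feasible
choice which is at least as good has positive coordinates and satisfies
$ay'_1+by'_2\leq(a+b)R$. Hence $|y'|\leq3R$, and so $y'=R$ by (\ref{multiply}). Thus
$\zeta=Rg^x$. In item (6) the bounds on $\hat y$ now say that $|g^{-x}\hat y|\leq R$. By
(\ref{multiply}) the new constraints of that item are equivalent to
$$|My|\leq R\qquad\text{and}\qquad\hat y=g^xMy.$$

Now let $\omega'=(\omega'_1,\omega'_2)$ be a direction which has an outcome of height at most
$R(x)/5$ in $\Pi_{k-1}$. In (\ref{direction}) take $a=3\omega'_1+2\omega'_2$ and
$b=2\omega'_1+3\omega'_2$. Then
$$\omega\cdot\hat y=(3a-2b)y_1+(3b-2a)y_2=5\,\omega'\cdot y.$$
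So the remaining stages optimize $\Pi_{k-1}$ in the direction $\omega'$, subject to the extra
conditions $|My|\leq R$. The solutions for $\omega'$ satisfy these conditions, and hence remain
the solutions. They extend the values found above to a feasible point of $\Pi_k$, because
all new integer variables are $O(2^{30T})$ and so respect the bounds $\pm2^{40T}$. We
conclude that $\omega$ has the outcome
$$\bigl(g^x,\ R(x)g^x,\ (g^xMy)_y\bigr),$$
where $y$ runs through the outcome of $\omega'$. This list determines both $x$ and the outcome
of $\omega'$. Its height is at most $R(x)\theta^x=O(\theta^{2x})$.

It remains to count. Let $h\leq T$ be large in terms of $k$. For $x\leq h/4$ the outcomes just
constructed have height at most $2^h$, since $\theta^{1/2}<2$. There are $\Omega(\log h)$
integers $j$ with $\sqrt h\leq3^j\leq h/8$. For each of them there are $\Omega(h/3^j)$ positive
integers $x\leq h/4$ which are divisible by $3^j$ but not by $3^{j+1}$. For such an $x$,
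(\ref{Rbounds}) gives $R(x)/5\geq2^{3^j/40}$. So by induction $\Pi_{k-1}$ has
$\Omega(3^j(\log h)^{k-1})$ outcomes of height at most $R(x)/5$, with a constant depending on
$k$. Summing over $x$ and $j$ gives $\Omega(h(\log h)^k)$ outcomes.
\end{proof}

\begin{theorem}\label{lower}
For all $d\geq2$ and $k\geq0$ there are $n=O(d(k+1)^2)$ and $c>0$ with the following property.
For every sufficiently large $\varphi$ there is a saturated lattice $\Lat\subseteq\Int^n$ of bit
size at most $\varphi$, with bounded fibers, such that some $d$-shadow of some fiber has at least
$$c\,\varphi^{d-1}(\log\varphi)^{k(d-1)}$$
vertices.
\end{theorem}

\begin{proof}
Let $X$ be the feasible set of $\Pi_k$. By Proposition \ref{program} we can choose
$N=\Omega(T(\log T)^k)$ directions with distinct outcomes, and we normalize them by
$\omega_1+\omega_2=1$. Define $\psi_i=y$ if the $i$-th stage is a varying stage $y$, and
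$\psi_i=(f,f)$ if it is a fixed stage $f$. Then $\omega\cdot\psi_i$ is the cost of the $i$-th
stage. Let $\psi=\sum_i\kappa^i\psi_i$. Since $X$ is finite, for small $\kappa>0$ the minimizers
of $\omega\cdot\psi$ on $X$ are the solutions for $\omega$, for each of our directions. All
solutions for one direction have the same image under $\psi$, and for small $\kappa$ distinct
outcomes give distinct images. So $\psi(X)$ contains $N$ points, each of which is the unique
minimizer of a positive direction. In particular their second coordinates are distinct.

Write $\psi=(\psi',\psi'')$, and map $X^{d-1}$ to $\Real^d$ by
$$(x_1,\ldots,x_{d-1})\mapsto
\Bigl(\sum_i\psi'(x_i),\ \psi''(x_1),\ \ldots,\ \psi''(x_{d-1})\Bigr).$$
Minimizing $(1,t_1,\ldots,t_{d-1})$ over the image amounts to minimizing $(1,t_i)$ over $\psi(X)$
separately for each $i$. Hence the convex hull of the image has at least $N^{d-1}$ vertices.

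Finally we realize $\conv(X^{d-1})$ as a fiber. The set $X^{d-1}$ consists of the lattice points of
a cube $[-2^{40T},2^{40T}]^m$ which satisfy a list of real inequalities, where both $m$ and the
length of the list are $O(d(k+1)^2)$. For one of these inequalities, consider the linear
conditions on $(a,b)$ saying that $a\cdot x\leq b$ at the lattice points of the cube which satisfy
it, and that $a\cdot x\geq b+1$ at the others. This system is feasible and has integer coefficients
of absolute value at most $2^{40T}$. By Cramer's rule it has an integer solution with entries
$2^{O(T)}$, where the constant depends on $d$ and $k$. Replacing every inequality in this way and
keeping those of the cube, we obtain
$$X^{d-1}=\{x\in\Int^m:Bx\leq u\}$$
with $B$ and $u$ integral. After a translation we have $0\in X^{d-1}$, so $u\in\nint^n$. The lattice
$\Lat=B\Int^m$ has bit size $O(T)$. It is saturated and has bounded fibers, because the rows of $B$
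include all the vectors $\pm e_i$. Since $x\mapsto u-Bx$ maps $\conv(X^{d-1})$ isomorphically onto
$P_u$, the polytope constructed above is a translate of a $d$-shadow of $P_u$. We finish by taking
$T$ to be a small constant multiple of $\varphi$, rounded to an integer.
\end{proof}

\begin{remark}
Let $e(n)$ be the infimum of all $e\geq0$ such that the $2$-shadows of the fibers of lattices in
$\Int^n$ have $O(\varphi(\log\varphi)^e)$ vertices. Corollary \ref{shadow} and Theorem \ref{lower} show
that $e(n)$ is finite and tends to infinity. More precisely, $c\sqrt n\leq e(n)\leq2^n$ for a constant
$c>0$ and all large $n$. We do not know the order of $e(n)$, or the least $n$ for which it is
positive.
\end{remark}

\end{document}
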